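\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[top=2.5cm,bottom=2.4cm,left=2.5cm,right=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\gh}{\hat{g}}
\newcommand{\gb}{\bar{g}}
\newcommand{\so}{\Sigma_0}
\newcommand{\eo}{\varepsilon_0}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Real}{\mathfrak{Re}}
\newcommand{\Ima}{\mathfrak{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\title{A Blue-Shift Instability of Anti-de Sitter Space\\ for the Vacuum Einstein Equations}
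\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been conjectured that anti-de Sitter space is nonlinearly unstable when reflecting boundary conditions are imposed at infinity. We prove that it is Lyapunov unstable in every Sobolev norm of sufficiently high order, for the vacuum Einstein equations in $3+1$ dimensions and without symmetry. More precisely, there are smooth initial data, arbitrarily small in $H^k$ at the level of curvature, whose evolution either leaves a fixed neighbourhood of anti-de Sitter space in a fixed norm or develops an arbitrarily large $H^k$ norm of the curvature. The mechanism is a blue-shift. We show that in any solution of non-zero mass which stays close to anti-de Sitter space, the time delays of suitable reflected light rays accumulate. Seen from a boosted frame, these rays gain energy by an arbitrarily large factor. A nonlinear version of Sbierski's characterisation of the energy of Gaussian beams turns this gain into growth of the curvature. We do not show that black holes form.
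\end{abstract}

\tableofcontents

\section{Introduction}

Sbierski showed in \cite{Sb} that the energy of a Gaussian beam along a null geodesic $\gamma$, measured with a timelike vector field $N$, follows $-g(N,\dot\gamma)$. Null geodesics with unbounded blue-shift therefore rule out uniform energy bounds for linear waves, as happens at the Cauchy horizon of a black hole. Here we carry this principle over to the vacuum Einstein equations
\begin{equation}\label{EE}
\mathrm{Ric}(\gh)=-3\gh
\end{equation}
in $3+1$ dimensions, and apply it to the stability problem for their simplest solution, anti-de Sitter space (AdS). Our main result, Theorem \ref{main}, implies the following:
\begin{equation}\label{rough}
\begin{split}
&\textnormal{With reflecting boundary conditions, AdS is a Lyapunov unstable solution}\\[-2pt]
&\textnormal{of \eqref{EE} in every Sobolev norm of sufficiently high order.}
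\end{split}
\end{equation}

In Part I we add a Gaussian beam to a solution of \eqref{EE} and follow it through its reflections at infinity. We show that the $k$-th order energy of the curvature becomes at least as large as the $(2k+3)$-rd power of the energy of the underlying ray, up to a constant factor.

In AdS itself the energy of every ray is conserved. In Part II we show that there are nevertheless arbitrarily small perturbations of AdS which, if they stay close to AdS, contain rays with an arbitrarily large blue-shift. This rests on three observations.
\begin{enumerate}
\item In AdS all light sent from a point at infinity refocuses at the antipodal point after time $\pi$. If the mass is not zero, the light is delayed.
\item If the solution stays close to AdS forever, then along some ray these delays add up to a delay of order one, and this ray keeps at least half of its energy. This holds however small the mass is, and it requires no further knowledge of the dynamics.
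\item The isometry group of AdS is not compact. In a frame with rapidity $\beta$, a delay of order one appears as a blue-shift by a factor of at least $c\,e^\beta$. Since the size of the perturbation can be chosen \emph{after} $\beta$, the boosted initial data are as small as we please.
\end{enumerate}
Physically, a weak but very fast lump of gravitational radiation oscillates in AdS and acts as a slingshot on a wave packet.

\subsubsection*{Outline of the paper}

Section \ref{review} discusses earlier work, Section \ref{statement} states the theorem, and Section \ref{notation} collects notation. In Part I, Sections \ref{geometry} and \ref{estimates} contain the geometry near infinity, a uniqueness statement and finite time estimates. The energy of a nonlinear Gaussian beam is the subject of Section \ref{beams}. In Part II, Sections \ref{delay} and \ref{accumulation} prove the first two observations, Section \ref{background} constructs the lump, and Section \ref{conclusion} completes the proof. The appendix proves a lemma on minimax values.

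\subsection{A brief review of the stability problem for anti-de Sitter space}\label{review}

The infinity of AdS is timelike, so \eqref{EE} has to be supplemented by boundary conditions. Friedrich \cite{Fri} proved local existence and uniqueness when the conformal structure at infinity is prescribed. If one prescribes that of AdS, the boundary reflects radiation. Linear fields then remain bounded but do not decay, see \cite{HLSW}.

Dafermos and Holzegel \cite{DH} conjectured in 2006 that AdS is nonlinearly unstable in this setting, and that arbitrarily small perturbations can form black holes. The stability question was also raised by Anderson \cite{And}. Bizo\'n and Rostworowski \cite{BR} found numerical evidence for a spherically symmetric scalar field, and identified a transfer of energy to high frequencies as the cause. A formal perturbative analysis in vacuum is given in \cite{DHS}. Moschidis proved black hole formation in spherical symmetry for null dust with an inner mirror \cite{Mos1} and for massless Vlasov matter \cite{Mos2}. His data are small in scale invariant norms of low regularity. The exchange of energy between crossing beams is central in those works, and appears heuristically in \cite{DFLY}. Kehle and Moschidis have announced inflation of higher Sobolev norms for a model quasilinear wave equation on Schwarzschild--AdS. We are not aware of an earlier proof of instability of AdS for the vacuum equations, or for any Einstein--matter system in norms of high regularity.

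We use several known ideas. The positivity of the time delay and its relation to the mass go back to Woolgar \cite{Woo}, Gao and Wald \cite{GW}, and Page, Surya and Woolgar \cite{PSW}. The rigidity argument is that of Galloway's null splitting theorem \cite{Gal}. To add up delays we use Chaperon's discrete action \cite{Cha} and its minimax values, cf.\ Viterbo \cite{Vit}. The monotonicity of such values was applied to causality by Chernov and Nemirovski \cite{CN}. Finally, deducing nonlinear instability from unbounded deformation along characteristics has a precedent in Koch's work on the Euler equations \cite{Koch}.

\subsection{Statement of the main theorem}\label{statement}

Let $\Sp^3_+$ be the closed hemisphere, with polar coordinates $\theta\in[0,\frac\pi2]$ and $\omega\in\Sp^2$. On $M:=\R\times\Sp^3_+$ set
\[
g_0:=-dt^2+d\theta^2+\sin^2\theta\,d\omega^2\;,\qquad \Omega:=\cos\theta\;.
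\]
Then $\Omega^{-2}g_0$ is the AdS metric. Infinity is $\I:=\partial M=\R\times\Sp^2$, with the metric $b:=-dt^2+d\omega^2$. We write $\Sigma_\tau:=\{t=\tau\}$.

\begin{definition}
A \emph{solution} on an open subset of $M$ is a Lorentzian metric $g$, regular up to $\I$, such that the \emph{physical metric} $\gh:=\Omega^{-2}g$ satisfies \eqref{EE} and the metric induced by $g$ on $\I$ is conformal to $b$. An \emph{isometry} between solutions is a local diffeomorphism of manifolds with boundary which preserves the physical metrics.

Let $g$ be a solution near $\so$. A \emph{development} of $g$ is a solution $g'$ on all of $M$ for which there is an isometry from a neighbourhood of $\so$, with the metric $g$, into $(M,g')$ that is the identity on $\so$ and on $\I$.
\end{definition}

By \cite{Fri}, a smooth development is a global solution of the initial boundary value problem with reflecting boundary conditions. No gauge condition is imposed on it.

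Let $W$ be the Weyl tensor. We measure the size of a solution at time $\tau$ by
\[
\|g\|_{k,\tau}:=\sum_{l\le k+2}\|\nabla_0^l(g-g_0)\|_{L^2(\Sigma_\tau)}+\sum_{l\le k}\big\|\nabla_0^l\big(\Omega^{-1}W(g)\big)\big\|_{L^2(\Sigma_\tau)}\;,
\]
where the connection $\nabla_0$ and the norms are those of $dt^2+g_{\Sp^3}$. The quantity that will grow is the physical curvature energy
\[
E_k(g,\tau):=\int_{\Sigma_\tau}|\hat\nabla^kW(\gh)|^2\,\vol\;.
\]
Here the connection and the volume form come from $\gh$, and the norm from $\gh+2\nu^\flat\otimes\nu^\flat$, where $\nu$ is the future $\gh$-unit normal of $\Sigma_\tau$. Finally, for a small absolute constant $\eo>0$, let
\[
\U:=\big\{\textnormal{solutions $g$ on $M$ with } \|g-g_0\|_{W^{20,\infty}(M)}\le\eo\big\}\;.
\]

\begin{theorem}\label{main}
There is an $\eo>0$ such that the following holds. For every integer $k\ge21$ and all $\delta,K>0$ there is a smooth solution $g$ near $\so$, isometric to Schwarzschild--AdS near $\I$, such that
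\[
\|g\|_{k,0}<\delta
\]
and such that every smooth development $g'\in\U$ of $g$ satisfies
\[
\sup_{\tau}E_k(g',\tau)>K\;.
\]
\end{theorem}

If $\sup_\tau\|g'\|_{k,\tau}$ is small enough, then $g'\in\U$ by Sobolev embedding, and $E_k(g',\tau)\le1$ for all $\tau$. Taking $K=1$ thus gives the precise form of \eqref{rough}.

\begin{corollary}
For every $k\ge21$ there is an $\varepsilon>0$ with the following property. For every $\delta>0$ there is a smooth solution $g$ near $\so$ with $\|g\|_{k,0}<\delta$ which has no smooth development $g'$ with $\sup_\tau\|g'\|_{k,\tau}<\varepsilon$.
\end{corollary}

Some comments on the scope of the theorem are in order.
\begin{enumerate}[i)]
\item The theorem gives an alternative: either the evolution fails to remain in $\U$, or the curvature energy exceeds $K$. We do not decide which occurs, and we obtain no bound on the time needed.
\item The full conjecture of \cite{DH} asks for black hole formation, which we do not prove. Nor do we treat data that are small in a norm of higher order than the one which grows.
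\item The numbers $20$ and $21$ are not optimised.
\end{enumerate}

\subsection{Notation}\label{notation}

The constant $\eo$ is decreased finitely many times, independently of $k$. The set $\U$ is invariant under time translations and compact in $C^{19}_{\mathrm{loc}}$. The constants $C,c>0$ may change from line to line, and $C_k,c_k$ depend only on $k$. A contraction of two tensors is written $A*B$, and $\odot$ is the Kulkarni--Nomizu product. The sectional curvature of orthonormal spacelike vectors $X,Y$ is $Rm(X,Y,Y,X)$. The map
\[
\iota(t,\omega):=(t+\pi,-\omega)
\]
is an isometry of $(\I,b)$. Isometries of AdS extend smoothly to $M$ and act conformally on $\I$. Those in the identity component commute with $\iota$.

\section{Part I: Gaussian beams for the Einstein equations}

\subsection{The geometry near infinity}\label{geometry}

Let $g\in\U$. Near $\I$ there are unique Fefferman--Graham (FG) coordinates $(z,t,\omega)$, extending those of $\I$, in which
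\[
z^2\gh=dz^2+b_z\;,\qquad b_0=b\;,
\]
see \cite{GL}. They are found by solving a non-characteristic first order equation. Hence they exist in a collar of uniform width and depend continuously on $g$, and $b_z$ is bounded in $C^{12}$. Their differentials differ from those of the original functions $(\frac\pi2-\theta,t,\omega)$ by $O(\eo+z)$.

Let $n:=\partial_z$, and let $\nabla$ and $P$ be the connection and the Schouten tensor of $z^2\gh$. The Einstein equations give $\nabla^2z=-zP$, so $\I$ is totally geodesic and $P(n,\cdot)=0$. The Bianchi identity says that $D:=z^{-1}W(z^2\gh)$ satisfies
\begin{equation}\label{bianchi}
\nabla^aD_{abcd}=0\;,\qquad\textnormal{and hence}\qquad\nabla_{[a}D_{bc]de}=0\;,\qquad \Box D=Rm*D\;.
\end{equation}
It forces $W(n,\cdot,\cdot,\cdot)=0$ and thus $W=0$ on $\I$, so that $D$ is regular there. The decomposition of the curvature and the Riccati equation for $\nabla^2z$ read
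\begin{equation}\label{transport}
Rm=zD+(z^2\gh)\odot P\;,\qquad \nabla_nP=zP^2+D(\cdot,n,n,\cdot)\;.
\end{equation}
By the Gauss equation, $P|_\I$ is the Schouten tensor of $b$, which is parallel. On $\I$ the tangential curl of $P$ equals $\pm D(n,\cdot,\cdot,\cdot)$. We obtain the boundary condition
\begin{equation}\label{bc}
D(n,X,Y,Z)=0\qquad\textnormal{for $X,Y,Z$ tangent to $\I$.}
\end{equation}
By \eqref{bianchi}, the symmetric tensor $D(\cdot,n,n,\cdot)$ is divergence free on $\I$. So the flux $\mathcal M(g)$ of $D(\cdot,n,n,\partial_t)$ through a cross section of $\I$ is independent of the cross section. Up to a constant factor this is the mass of \cite{AM}. For Schwarzschild--AdS it is a non-zero multiple of the mass parameter.

For a small $z_0>0$ we now define a global metric $\gb:=F(z)^2\gh$. Here $F$ is smooth and non-decreasing, $F(z)=z$ for $z\le z_0$, and $F=1$ outside $\{z<2z_0\}$. With $D:=F^{-1}W(\gb)$, the equations \eqref{bianchi} hold for $\gb$ on all of $M$. We also use \emph{adapted coordinates}, which interpolate between the FG coordinates in $\{z\le3z_0\}$ and the original ones outside $\{z<6z_0\}$. Their time slices are uniformly spacelike.

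Since $\partial_zb_z=0$ on $\I$, reflecting $\gb$ across $\I$ yields a $C^{2,1}$ metric on the \emph{double} $\R\times\Sp^3$. A \emph{ray} is a future directed null geodesic $\gamma$ of the double which does not lie in $\I$, folded back into $M$. It meets $\I$ transversally. Its \emph{momentum} $\xi:=-\gb(\dot\gamma,\cdot)$ is propagated in a conformally invariant way, and the restriction of $\xi$ to $T\I$ is preserved at reflections. At interior points its physical energy is
\[
\hat E:=\xi(\nu)\;,\qquad\textnormal{which is comparable to }\ \Omega\,\xi(\partial_t)\;.
\]

We call a component of a tensor at $\I$ \emph{odd} if it has an odd number of indices in the direction $n$, the others being tangential. Let $\langle j\rangle$ denote any sum of terms $\nabla^aRm*\nabla^{j-a}D$ with coefficients polynomial in $n$, and let $\langle j\rangle=0$ for $j<0$.

\begin{lemma}\label{parity}
If $g$ is smooth, the odd components of $\nabla^lD$ on $\I$ are of the form $\langle l-2\rangle$.
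\end{lemma}

\begin{proof}
The case $l=0$ is \eqref{bc}. For $l\ge1$ we may reorder the derivatives at the cost of terms $\langle l-2\rangle$. If one of them is tangential, we move it to the outside and differentiate the statement for $l-1$ along $\I$, where $n$ is parallel. If all of them are normal, we first use \eqref{bianchi} to express $\nabla_nD$ by tangential derivatives of $D$. This relation respects parity.
\end{proof}

\subsection{Uniqueness and finite time estimates}\label{estimates}

We use the Bel--Robinson tensor $Q$, see \cite[Chapter 7]{CK}. Let $e_0$ be a unit timelike vector field tangent to $\I$, and let $U$ have the symmetries of a Weyl tensor. The current $Q[U](e_0,e_0,e_0,\cdot)$ has flux density comparable to $|U|^2$ through spacelike hypersurfaces, and its divergence is $O(|U|^2+|U||\dv\,U|)$. Its flux through $\I$ vanishes if $U$ is purely even or purely odd there.

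\begin{lemma}\label{unique}
Let $g_1$ be a solution on $I\times\Sp^3_+$, where $I\ni0$ is an open interval, with $\|g_1-g_0\|_{W^{20,\infty}}\le\eo$, and let $g_2\in\U$. Let $\Psi$ be an isometry from a neighbourhood of $\so$ into $(M,g_2)$ which agrees on $\I$ with an isometry $A$ of AdS. Then $\Psi$ extends to an isometry on $I\times\Sp^3_+$ which agrees with $A$ on $\I$.
\end{lemma}

\begin{proof}
We first show that two solutions in FG coordinates which agree in $\{z\le z_1\}$ up to the time $t_1$ also agree in the wedge $\{0\le 2(t-t_1)\le z_1-z\}$, if $z_1$ is small. For each of them, transport orthonormal frames of $\I$ parallelly along $n$. Let $X$ collect the frame coefficients, the connection form and the frame components of $P$. The $z$-derivative of the frame is given by $\nabla n=-zP$, and that of the connection form by $Rm(n,\cdot)$. By \eqref{transport}, $\partial_zX$ is therefore a smooth function of $z$, $X$ and the frame components of $D$. The values of $X$ on $\I$ are the same for both solutions. So the differences satisfy $\|\delta X\|_{L^2}\le C\|\delta D\|_{L^2}$ on each time slice of the wedge. Moreover $\dv\,\delta D=O(|\delta X|+|\delta D|)$, and $\delta D$ is even on $\I$. The future boundary of the wedge is spacelike. The Bel--Robinson estimate and Gronwall's inequality give $\delta D=0$, and then $\delta X=0$.

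Now suppose that $\Psi$ is defined for $0\le t<t^*$, with $t^*\in I$. It maps the FG coordinates of $g_1$ to those of $A^*\gh_2$, followed by $A$. Apply the first paragraph with $t_1=t^*-z_1/5$. The FG time differs from the original one by at most $z/10$, so $\Psi$ extends to a neighbourhood of $\Sigma_{t^*}\cap\I$.

The null geodesics of $\gh_2$ reach $\I$ and are thus complete. The formula $\Psi(\exp L)=\exp(\Psi_*L)$, for null vectors $L$ based slightly before $t^*$, therefore extends $\Psi$ regularly to the interior of $\Sigma_{t^*}$. Local geometric uniqueness for the Cauchy problem for \eqref{EE} extends it beyond. Isometries are determined by their $1$-jets, so the extensions fit together. Negative times are treated in the same way.
\end{proof}

\begin{lemma}\label{bounds}
Let $g\in\U$ be smooth, and suppose that in adapted coordinates $\|\nabla^lD\|_{L^2(t=0)}\le B$ for $l\le k$. Then for $0\le\tau\le T$ and $l\le k$ the metric $\gb$ satisfies
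\[
\|\nabla^lD\|_{L^2(t=\tau)}+\|\nabla^lRm\|_{L^2(t=\tau)}\le C(k,z_0,T,B)\;.
\]
\end{lemma}

\begin{proof}
The curvature of $\gb$ is a smooth function of $D$ and, in $\{z\le2z_0\}$, of $z$, $n$ and $P$. So it suffices to bound $\nabla^lD$ on $M$ and $\nabla^lP$ in $\{z\le3z_0\}$. For $l\le8$ they are bounded pointwise because $g\in\U$. Assume that the orders below $l$ are bounded in $L^2$. The orders up to $l-3$ are then bounded pointwise. Hence in a product with at most $l$ derivatives in total, all factors but one are bounded pointwise.

Regard $\nabla^lD$ as a tensor valued Weyl field. Its divergence is $\langle l-1\rangle$, which is bounded in $L^2$. Let $Z=\langle l-2\rangle$ be its odd part on $\I$. Extend $Z$ to the collar by the same formula, project onto tensor valued Weyl fields, and cut off. Then $Z$ and $\nabla Z$ are bounded in $L^2$. On $\I$, each frame component of $\nabla^lD-Z$ in the $l$ derivative indices is a purely even or purely odd Weyl field. The Bel--Robinson estimate, summed over these components, bounds $\nabla^lD$.

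Commuting \eqref{transport} gives $|\nabla_n\nabla^lP|\le C|\nabla^lP|$ up to terms which are now bounded in $L^2$. On $\I$ the tangential derivatives of $P$ vanish. The other components of $\nabla^lP|_\I$ are given, by \eqref{transport}, in terms of $\nabla^{l-1}D$ and lower order terms. They are bounded in $L^2(\Sp^2)$ by the trace theorem. Integrating along $n$, which is tangent to the slices, bounds $\nabla^lP$.
\end{proof}

\subsection{The energy of a nonlinear Gaussian beam}\label{beams}

Let $\mathcal C(h,\kappa)=0$ denote the constraint equations for \eqref{EE}, where $h$ is the induced metric and $\kappa=\frac12\mathcal L_\nu\gh$. Elements of the kernel of the adjoint of the linearisation of $\mathcal C$ are called Killing initial data (KIDs). They are the parallel sections of a connection on a bundle of finite rank, and they correspond to Killing fields of the domain of dependence \cite{Mon}. We need the following result.

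\begin{theorem}[Corvino \cite{Cor}, Corvino--Schoen \cite{CS}, Chru\'sciel--Delay \cite{CD}]\label{gluing}
Let $(h,\kappa)$ be a smooth solution of the constraints on a compact connected domain $\D$ with smooth boundary, and let $\mathcal K$ be its space of KIDs. Fix $l$ and a compact subset $\D'$ of the interior. There are $l'$ and a smooth weight $\varrho\ge0$, not identically zero, with the following property. Any smooth data which are sufficiently $C^{l'}$-close to $(h,\kappa)$, and for which $\mathcal C$ is supported in $\D'$, admit a smooth correction after which $\mathcal C\in\varrho\mathcal K$. The correction vanishes to infinite order on $\partial\D$, has $C^l$ norm $O(\|\mathcal C\|_{C^{l'}})$, and depends continuously on the data.

For $\kappa=0$ the same holds for the scalar curvature equation alone, with $\mathcal K$ the space of static potentials. If everything is invariant under an isometric involution, so is the correction.
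\end{theorem}

The next theorem is the main result of Part I.

\begin{theorem}\label{beam}
Let $k\ge21$. Let $g$ be a smooth solution near $\so$ with $\|g-g_0\|_{C^{20}}<\eo$ whose physical data on the interior of $\so$ have no KIDs. Let $\xi$ be the momentum of a ray at an interior point $x\in\so$, normalised by $|\xi|_{T\so}|_{g_0}=1$, and let $\alpha>0$. Then for large $\lambda$ there are smooth solutions $g_\lambda$ near $\so$, equal to $g$ near $\I$, such that
\begin{equation}\label{size}
\limsup_{\lambda\to\infty}\|g_\lambda\|_{k,0}\le\|g\|_{k,0}+C_k\alpha
\end{equation}
and such that the following holds. If every $g_\lambda$ has a smooth development $g'_\lambda\in\U$, then along a subsequence $g_\lambda'$ converges to a development $g'\in\U$ of $g$, and
\begin{equation}\label{lower}
\liminf_{\lambda\to\infty}\;\sup_\tau E_k(g'_\lambda,\tau)\ge c_k\,\alpha^2\,\hat E(T)^{2k+3}\;.
\end{equation}
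Here $\hat E$ is the energy of the ray $\gamma$ of $g'$ with initial data $(x,\xi)$, and $T>0$ is any time at which $\gamma$ is not on $\I$.
\end{theorem}

It is essential that $c_k$ and $C_k$ do not depend on $T$ or on the ray.

\begin{proof}
\emph{Step 1: The initial data.} Take coordinates $y$ on $\so$ centred at $x$, and set
\[
w:=\lambda^{3/4}a\,e^{i\lambda\varphi}\;,\qquad\varphi:=\xi_iy^i+i|y|^2\;.
\]
Here $a$ is a cut-off function, constant near $x$, with $\hat E(0)\int|w|^2\vol_h\to1$. Let $p$ be a real symmetric $2$-tensor on $\so$ which at $x$ has unit length, is trace free, and is transverse to $\xi$. We add to the data $(h,\kappa)$ of $\gh$ the terms
\[
\delta h:=\alpha\lambda^{-k-2}\,\Real(w)\,p\;,\qquad\delta\kappa:=\tfrac12\alpha\lambda^{-k-1}\,\hat E(0)\,\Real(iw)\,p\;.
\]
The leading terms in $\lambda$ of the linearised constraints vanish at $x$, and a factor $|y|$ gains $\lambda^{-1/2}$ against $w$. So the new data satisfy $\|\mathcal C\|_{H^j}=O(\lambda^{j-k-1/2})$ for all $j$.

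We first remove this error in a small ball $B_1$ around $x$. We add $(uh,\mathcal L^\circ_Yh)$, where $\mathcal L^\circ_Yh$ is the trace free part of $\mathcal L_Yh$ and $(u,Y)$ vanishes on $\partial B_1$. The constraints become a strongly elliptic system for $(u,Y)$, whose linearisation is invertible if $B_1$ is small. The inverse function theorem in $H^4$, followed by elliptic regularity and the Moser product estimates, gives a smooth solution with
\[
\|(u,Y)\|_{H^{j+2}}=O(\lambda^{j-k-1/2})\;,\qquad j\ge2\;.
\]

Spaces of KIDs are finite dimensional and decrease as the connected domain grows, and KIDs extend across an isolated point. So there are a compact domain $\D$ containing $\bar B_1$ in its interior and a ball $B_2\Subset B_1$ around $x$ such that $\D\setminus B_2$ carries no KIDs. We choose $a$ to be supported in $B_2$. Away from the support of $a$ the elliptic system is independent of $\lambda$, so there $(u,Y)\to0$ in $C^\infty$. We cut off $(u,Y)$ within $B_1\setminus\bar B_2$ and apply Theorem \ref{gluing} on $\D\setminus B_2$ with $l=k+3$. The result is a smooth solution of the constraints. It equals $(h,\kappa)$ outside $\D$, and it differs from $(h+\delta h,\kappa+\delta\kappa)$ by $o(\lambda^{j-k})$ in $H^{j+2}\times H^{j+1}$ for $j=k,k+1$.

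Now solve \eqref{EE} in the wave map gauge relative to $\gh$, with unchanged initial lapse and shift. The data converge to $(h,\kappa)$ in $H^{k+1}\times H^k$. By Cauchy stability and finite speed of propagation we obtain solutions $g_\lambda$ on a fixed neighbourhood of $\so$. They equal $g$ on a fixed neighbourhood of $\I$ and converge to $g$ in $C^{20}$.

We have $|\Omega^2\delta h|_{g_0}\le C\alpha\lambda^{-k-2}|w|$ and $\int|w|^2\vol_{g_0}\le C\,\Omega(x)^2$. To leading order each derivative $\nabla_0$ costs a factor $C\lambda$. This proves \eqref{size}. Evaluating the principal part of the curvature on a plane wave, we also find, in $L^2(\D)$ and for $j=0,1$,
\begin{equation}\label{initial}
\hat\nabla_\nu^j\hat\nabla^kW(\gh_\lambda)=\hat\nabla_\nu^j\hat\nabla^kW(\gh)\pm\tfrac\alpha2\,\Real\big(i^k(i\lambda\hat E(0))^j\,w\big)\,\Pi+o(\lambda^j)\;,
\end{equation}
where
\[
\Pi:=\xi^{\otimes k}\otimes\big((\xi\otimes\xi)\odot p\big)\;.
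\]

\emph{Step 2: The limit.} Pass to a subsequence along which $g'_\lambda\to g'\in\U$. By Lemma \ref{unique}, the isometries from $g_\lambda$ to $g'_\lambda$ are defined on a fixed neighbourhood of $\so$. They are determined by FG coordinates near $\I$, and by Gaussian normal coordinates of $\so$ elsewhere. So they converge near $\so$, and $g'$ is a development of $g$.

Fix $T$. Choose $z_0$ so small that $\D$ and $\gamma(T)$ lie outside $\{z\le7z_0\}$, and that the part of the adapted slice $\{t=0\}$ in $\{z\le6z_0\}$ comes from the region where $g_\lambda=g$. By Step 1, Lemma \ref{bounds} applies to $g'_\lambda$ with $B$ independent of $\lambda$. From now on $\nabla$, $\Box$ and $D$ refer to the metric $\gb$ of $g'_\lambda$, and $U:=\nabla^kD$. Lemmas \ref{parity} and \ref{bounds} give the following bounds for $0\le t\le T$, uniformly in $\lambda$:
\begin{enumerate}[a)]
\item $U$ and $\Box U=\langle k\rangle$ are bounded in $L^2$.
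\item The odd part $\langle k-2\rangle$ of $U$ is bounded in $L^\infty(\I)$, since it is bounded in $H^2$ on the slices.
\item The odd part $\langle k-1\rangle$ of $\nabla U$ is bounded in $L^2(\I)$.
\end{enumerate}
We extend $U$ to the double by reflection. The jumps of $U$ and $\nabla U$ across $\I$ are twice their odd parts.

\emph{Step 3: A test beam.} Let $\gamma_\lambda$ be the null geodesic of the double through $x$ with spatial momentum $\xi|_{T\so}$. The metrics converge in $C^2$, so $\gamma_\lambda$ converges to the unfolded ray $\gamma$. In a stereographic chart of $\Sp^3$ write $\gamma_\lambda=(t,y(t))$ and $\tilde y=y-y(t)$. We extend $w$, up to an error which is negligible in \eqref{initial}, to a Gaussian beam as in \cite{Ral,Sb}:
\[
w=\lambda^{3/4}a(t)\,e^{i\lambda\phi}\;,\qquad\phi=\xi_i(t)\tilde y^i+\tfrac12H_{ij}(t)\tilde y^i\tilde y^j\;,
\]
cut off away from $\gamma_\lambda$. The matrix $H$ solves a Riccati equation which preserves $\Ima H>0$, and $a$ solves the transport equation along $\gamma_\lambda$.

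The uniform $C^{2,1}$ bound on the metrics is enough for this construction. Indeed, both equations have Lipschitz coefficients, so $H$ and $a$ are bounded in $C^{1,1}$. The errors in the eikonal and transport equations are $O(|\tilde y|^3)$ and $O(|\tilde y|)$. Hence $\|\Box w\|_{L^2}=O(\lambda^{1/2})$. Integrating $\dv\,\Ima(\bar w\nabla w)=\Ima(\bar w\Box w)$ gives the approximate conservation law of \cite{Sb}: for $\tau$ near $T$,
\begin{equation}\label{number}
\hat E(\tau)\int_{t=\tau}|w|^2\,\vol\longrightarrow1\;.
\end{equation}

Transport $\Pi$ parallelly along $\gamma$. It keeps its form, with $p$ a unit trace free tensor on $\xi^\perp/\xi$. Its norm at $\gamma(T)$ is therefore $c_k\hat E(T)^{k+2}$. Let $\Theta$ be a real tensor field of the same rank whose components depend only on $t$ and which is parallel along $\gamma_\lambda$. We choose it so that, in the limit, $\Theta$ has norm one at time $T$ and
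\[
\Theta\cdot\Pi=c_k\hat E(T)^{k+2}\;.
\]
This Lorentzian contraction is constant along $\gamma$. The beam $V:=\bar w\,\Theta$ satisfies $\|\Box V\|_{L^2}=O(\lambda^{1/2})$. Since $\gamma$ crosses $\I$ transversally, we also have $\|V\|_{L^2(\I)}=O(1)$ and $\|\nabla V\|_{L^1(\I)}=O(\lambda^{1/4})$.

\emph{Step 4: Green's formula.} Let $\chi(t)$ decrease from $1$ to $0$ on an interval $[T',T]$. We take it so short that on it $\gamma$ stays outside $\{z\le6z_0\}$, $|\Theta|\le2$ and $\hat E\le2\hat E(T)$. Apply Green's formula to $U$ and $\chi V$ on both halves of the double. By b) and c), the terms on $\I$ are $O(\lambda^{1/4})$. By a), all bulk terms but one are $O(\lambda^{1/2})$. Thus
\[
\Big|\int_{\so}\big(\nabla_\nu U\cdot V-U\cdot\nabla_\nu V\big)\vol\,\Big|\le2\,\Big|\int U\cdot\nabla^\mu\chi\nabla_\mu V\;\vol_{\gb}\Big|+O(\lambda^{1/2})\;.
\]
Insert \eqref{initial} on the left. The background term contributes $o(\lambda)$, since $\|w\|_{L^1}\to0$, and so does the oscillatory term containing $\bar w^2$. So the left hand side is $\frac12\alpha\lambda\,\Theta\cdot\Pi+o(\lambda)$.

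On the right, $\gb$ is the physical metric near the part of $\gamma$ where $\chi'\neq0$. By the Cauchy--Schwarz inequality and \eqref{number}, the right hand side is at most
\[
C_k\,\lambda\,\hat E(T)^{1/2}\,\sup_\tau E_k(g'_\lambda,\tau)^{1/2}+o(\lambda)\;.
\]
Dividing by $\lambda$ proves \eqref{lower}.
\end{proof}

\section{Part II: The blue-shift near anti-de Sitter space}

\subsection{The time delay of a single passage}\label{delay}

Let $g\in\U$. For $q\in\I$ let $\V_q\subset T^*_q\I$ be the open cone of timelike covectors with $\xi(\partial_t)>0$, and set $|\xi|_b:=\sqrt{-b^{-1}(\xi,\xi)}$. Each $\xi\in\V_q$ is the tangential momentum of a unique ray leaving $q$. The next point of this ray on $\I$, with the tangential momentum there, defines the \emph{return map} $\B(q,\xi)$. In AdS, $\B$ is the map induced by $\iota$. In general we write
\[
\B(q,\xi)=\iota(q',\xi')\;,\qquad q'=\exp_qv\;,\qquad\eta:=(d_v\exp_q)^*\xi'\in T^*_q\I\;,
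\]
where $\exp$ is the exponential map of $b$ and $v$ is small. The \emph{delay function} is
\[
f(q,\eta):=\eta(v)\quad\textnormal{for }\eta\in\V_q\;,\qquad f(q,\eta):=0\quad\textnormal{otherwise.}
\]
The following lemma shows that $f$ is well defined and generates $\B$.

\begin{lemma}\label{generating}
\begin{enumerate}[i)]
\item The map $\xi\mapsto\eta$ is a diffeomorphism of $\V_q$, with $|\eta-\xi|\le C\eo|\xi|$ and $|v|\le C\eo$. At some point of the ray before its return, $\hat E\ge c|\xi|_b$.
\item The function $f$ is $C^1$ for $\eta\neq0$ and homogeneous of degree one in $\eta$. It depends continuously on $g$, and $|f|+|\partial_qf|+|\eta||\partial_\eta f|\le C\eo|\eta|$.
\item Let $G(q,q',\eta):=f(q,\eta)-\eta(\exp_q^{-1}q')$, with $q'$ now an independent variable. For $\eta\in\V_q$, the equation $\partial_\eta G=0$ holds exactly when $q'$ is the point defined above. In that case $G=0$, $\partial_qG=\xi$ and $\partial_{q'}G=-\xi'$.
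\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $g$ conformally so that it induces $b$ on $\I$ and $\I$ is totally geodesic, and extend it to $\R\times\Sp^3$. We can keep it $O(\eo)$-close to $g_0$ in $C^{12}$. Normalise $\xi(\partial_t)=1$ and put $a:=|\xi|_b$. The initial velocities $-\xi^\sharp+an$ form a closed hemisphere if we include $a=0$. Let $\gamma(\sigma)$ be the corresponding geodesics.

For $a=0$ the geodesic lies in $\I$. So $\Omega(\gamma(\sigma))/a$ is regular on the closed hemisphere and $C^8$-close to $\sin\sigma$. Its first positive zero $\sigma^*$ is thus a regular function, close to $\pi$. It follows that $v$ and $\eta-\xi$ are $O(\eo)$ in $C^3$ on the closed hemisphere. At $\sigma=\frac\pi2$ we have $\Omega\ge a/2$, which gives the bound on $\hat E$.

We claim that $v=O(a)$ and $\eta-\xi=O(a^2)$. Along a null geodesic in $\I$ the Weyl tensor vanishes, so the tidal tensor on $\dot\gamma^\perp/\dot\gamma$ is a multiple of the identity. By the Gauss equation this multiple is the one for $b$, namely $1$. Hence $\partial_a\gamma=\sin\sigma\cdot n$ at $a=0$. So $\sigma^*=\pi$ and $v=0$ there. Moreover, to first order in $a$ the pair $(q',\xi')$ moves only along the geodesic flow of $b$, through the change in $\sigma^*$. By the Gauss lemma this motion does not change $\eta$. The claim follows.

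Since $a^2$ is a regular coordinate on $T^*_q\I$ near $\partial\V_q$, the function $\eta-\xi$, extended by zero outside $\V_q$, has Lipschitz constant $O(\eo)$ in $\xi$. So $\xi\mapsto\eta$ is a homeomorphism of $T^*_q\I$ which is the identity outside $\V_q$. This proves i).

For a family of null geodesics the first variation formula gives $\xi'\cdot dq'=\xi\cdot dq$. On the graph $q'=q'(q,\eta)$ we have $G=0$ and $\partial_{q'}G=-\xi'$ by definition. Differentiating $G=0$ along the graph yields
\[
\partial_qG\cdot dq+\partial_\eta G\cdot d\eta=\xi\cdot dq\;.
\]
Hence $\partial_\eta f=v$, and iii) follows. It also follows that the horizontal derivative of $f$ is $\partial_qf=\xi-\eta+O(|v||\eta|)$. Both derivatives tend to zero at $\partial\V_q$, which proves ii).
\end{proof}

\begin{proposition}\label{positive}
Let $g\in\U$ with $\mathcal M(g)\ne0$. Then $f(q,\eta)>0$ for all $\eta\in\V_q$, and $\inf_{q\in\I}f(q,dt)>0$.
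\end{proposition}

\begin{proof}
The second statement follows from the first. Indeed, the closure of the set of time translates of $g$ is compact in $\U$, and $\mathcal M$ is constant on it.

Suppose that the first statement fails at $q$. Then the minimum of $f(q,\cdot)$ on the disc $\{\eta\in\bar\V_q:\eta(\partial_t)=1\}$ is non-positive and is attained at an interior point. There $v=\partial_\eta f$ has no component along $\Sp^2$, so $v=f\partial_t$. Thus a ray from $q$ returns at $\iota(q)-s\partial_t$ for some $s\ge0$.

\emph{An achronal ray.} We work in the double, which is globally hyperbolic. Let $s^*\ge s$ be the largest number with $\iota(q)-s^*\partial_t\in J^+(q)$. This point does not lie in $I^+(q)$, so a null geodesic joins $q$ to it. If $s^*>0$, this geodesic does not lie in $\I$, because null geodesics of $b$ need time $\pi$ to reach the antipode. If $s^*=0$, we take the ray already found. In both cases there is a ray from $q$ whose first return point $q_1$ is not in $I^+(q)$.

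\emph{The light cone refocuses.} Let $C^+$ be swept out by the rays leaving $q$ during a time $\frac{3\pi}4$, and let $C^-$ be swept out by the rays arriving at $q_1$ during a time $\frac{3\pi}4$. Since $g$ is close to $g_0$, these are regular null hypersurfaces in the interior of $M$. For $\gh$, the generators of $C^+$ are past complete and those of $C^-$ are future complete. By the Raychaudhuri equation, the expansion of $C^+$ is non-positive and that of $C^-$ is non-negative. Since $q_1\notin I^+(q)$, the cone $C^+$ does not enter $I^-(q_1)$. So near any common point $C^+$ lies to the future of $C^-$. By the strong maximum principle for null hypersurfaces \cite[Theorem II.1]{Gal}, the two coincide near that point.

Consider the rays from $q$ which lie in $C^-$ at time $t(q)+\frac\pi2$. We have shown that they form a non-empty open subset of the open hemisphere of directions, and this subset is clearly closed. So all rays from $q$ return at $q_1$. Letting $a\to0$ gives $q_1=\iota(q)$. These rays form a null hypersurface $C$ with complete generators. By the Raychaudhuri equation its expansion and shear vanish.

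\emph{The mass vanishes.} Take a Newman--Penrose frame adapted to the generator $L$ of $C$. Since $C$ is totally geodesic, the Riccati and Codazzi equations give $\Psi_0=\Psi_1=0$ for $\gh$. The Bianchi identity then says that $\Psi_2$ is constant along the generators. Now $\Psi_2^2$ is a multiple of the quadratic scalar invariant of the Weyl tensor, so $\Psi_2=O(\Omega^3)$, and therefore $\Psi_2=0$. The same components of $D$ vanish on $C$. By continuity they vanish on the light cone of $q$ within $\I$, up to $\iota(q)$. There $n$ is a unit vector orthogonal to $L$, and $D(L,n,n,\cdot)$ involves only these components. So the flux of $D(\cdot,n,n,\partial_t)$ through this cone is zero. The cone is a Lipschitz cross section of $\I$. Hence $\mathcal M(g)=0$, a contradiction.
\end{proof}

\subsection{The accumulation of the delays}\label{accumulation}

Positivity of $f$ does not imply that each ray arrives later in $t$, since rays are also deflected. In addition we need to control the energy of the delayed ray. We therefore select the ray variationally. Fix $\omega_0\in\Sp^2$.

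\begin{theorem}\label{accumulate}
Let $g\in\U$ with $\mathcal M(g)\ne0$. Then there are $s\in[0,2\pi]$, $j\ge10$ and an orbit $(q_i,\xi_i)=\B^i(q_0,\xi_0)$ such that
\[
q_0=(s,\omega_0)\;,\qquad\xi_0(\partial_t)\le2\;,\qquad\xi_j=dt\;,\qquad\tfrac12\le t(q_j)-s-j\pi\le2\;.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{generating} and Proposition \ref{positive} we have $f\ge0$ and $c_*\le f(q,dt)\le\frac1{10}$, with some $c_*>0$ that depends on $g$. Fix an integer $N>3+1/c_*$. Let $f_*:=\psi(|\eta|)f$, where $\psi\in C_0^\infty((0,\infty),[0,1])$ equals $1$ on $[4^{-N},4^N]$ and $|r\psi'(r)|\le1$. Let $\rho:\R^3\to\R^3$ be smooth, compactly supported, and equal to the identity on the unit ball.

\emph{The discrete action.} Given $s$ and $v_1,\dots,v_N\in\R^3$, define
\[
q_0:=(s,\omega_0)\;,\qquad q_i:=\iota\big(\exp_{q_{i-1}}\rho(v_i)\big)\;.
\]
Here we identify $T_{q_i}\I$ with $\R^3$ by carrying a fixed orthonormal frame at $q_0$, containing $\partial_t$, along this chain by parallel transport and by $\iota$. For parameters $\sigma\in[0,1]^N$ set
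\[
S(v,\zeta):=\sum_{i=1}^N\big[\sigma_if_*(q_{i-1},\eta_i)-\zeta_i\cdot v_i\big]\;,\qquad\eta_i:=dt+\zeta_i\;,\quad\zeta_i\in\R^3\;.
\]
This is a non-degenerate quadratic form on $\R^{6N}$ plus a $C^1$ function which is bounded together with its derivatives. Let $u(s;\sigma)$ be its minimax value, as defined in Appendix \ref{minimax}. Write $u_j(s)$ for its value when the first $j$ entries of $\sigma$ are $1$ and the others are $0$. Then $u_0=0$.

At a critical point $v_i=\sigma_i\partial_\eta f_*$ is small, so $\rho(v_i)=v_i$. Nearby we may use $(q_i,\eta_i)$ as variables. Since $dt$ is parallel,
\[
S=\sum_{i=1}^NG_i(q_{i-1},\iota^{-1}q_i,\eta_i)+t(q_N)-s-N\pi\;,
\]
where $G_i$ is $G$ with $f$ replaced by $\sigma_if_*$. If $\sigma_i=0$ for $i>j$, then $v_i=0$ for $i>j$, and stationarity in $q_N,\dots,q_j$ gives $\eta_N=\dots=\eta_j=dt$.

\emph{Dependence on $j$.} In this situation $\partial_{\sigma_j}S=f(q_{j-1},dt)$ at all critical points. Lemma \ref{derivative} gives
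\begin{equation}\label{step}
c_*\le u_j(s)-u_{j-1}(s)\le\tfrac1{10}\;.
\end{equation}

\emph{Dependence on $s$.} Let moreover $\sigma_1=\dots=\sigma_j=1$. We go backwards from $\eta_j=dt$ and use Lemma \ref{generating}. Suppose that $\eta_i$ lies in $\V_{q_{i-1}}$ and in the interior of $\{\psi=1\}$. Then the $i$-th step is a passage of a ray, with initial momentum $\xi_{i-1}\in\V_{q_{i-1}}$. For $i>1$, stationarity in $q_{i-1}$ says that $\eta_{i-1}$ is the pull-back of $\xi_{i-1}$. It lies in $\V_{q_{i-2}}$, since otherwise $v_{i-1}=0$ and the pull-back would be by $\iota$ alone. Its norm is within a factor $2$ of that of $\eta_i$, so the induction continues. Hence every critical point is an orbit $(q_i,\xi_i)_{i\le j}$ of $\B$, and at this point
\begin{equation}\label{critical}
\xi_j=dt\;,\qquad S=t(q_j)-s-j\pi\;,\qquad\partial_sS=\xi_0(\partial_t)-1\;.
\end{equation}

\emph{A comparison.} We claim that for $j\le N-2$
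\begin{equation}\label{shift}
u_j(2\pi)\le u_{j+2}(0)\;.
\end{equation}
Start from the function which defines $u_{j+2}(0)$ and set $\sigma_1=\sigma_2=0$. Since $f\ge0$, this does not increase the minimax value. Next replace $\rho(v_1)$ and $\rho(v_2)$ by $\vartheta\rho(v_1)$ and $\vartheta\rho(v_2)$, with $0\le\vartheta\le1$. All critical points have $v_1=v_2=0$, and thus $\partial_\vartheta S=0$. By Lemma \ref{derivative} the minimax value is independent of $\vartheta$. For $\vartheta=0$ we have $q_2=(2\pi,\omega_0)$. Up to a permutation of the pairs $(v_i,\zeta_i)$, the function is then the one which defines $u_j(2\pi)$. This proves \eqref{shift}.

\emph{Choice of the ray.} Let $j$ be the first index with $u_j(0)\ge1$. By \eqref{step}, $10\le j\le N-2$. By \eqref{step} and \eqref{shift}, $u_j(2\pi)\le\frac{13}{10}$. Suppose that $u_j'>1$ almost everywhere on $\{s\in[0,2\pi]:\frac12\le u_j(s)\le2\}$. Then the Lipschitz function $u_j$ would reach the value $2$ by $s=1$ and could not fall below it again, which is impossible. So there is a point of differentiability $s$ with $\frac12\le u_j(s)\le2$ and $u_j'(s)\le1$. Lemma \ref{derivative} provides a critical point with $S=u_j(s)$ and $\partial_sS\le1$. By \eqref{critical} it is the desired orbit.
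\end{proof}

\subsection{A small lump of gravitational radiation}\label{background}

Let $h_0$ be the hyperbolic metric on the interior of $\so$, and let $h_m$ be the metric of the static slice of Schwarzschild--AdS with mass $m$ and area radius $r=\tan\theta$. In these coordinates Schwarzschild--AdS is a smooth solution near $\I$. Let $B_\sigma:=\so\cap\{\theta\le\sigma\}$.

\begin{lemma}\label{lump}
Let $0<\sigma<\frac\pi4$ and $l\ge3$. There are smooth metrics $h$ of scalar curvature $-6$ which equal $h_m$ outside $B_\sigma$, with $m>0$ arbitrarily small, which are arbitrarily $C^l$-close to $h_0$ on $B_\sigma$, and such that $(h,0)$ has no KIDs on $B_{2\sigma}$.
\end{lemma}

\begin{proof}
Every ball supports a non-zero trace free and divergence free symmetric tensor. In flat space one can take a linearised Cotton tensor, and the condition is conformally covariant. Let $\dot h$ be such a tensor for $h_0$ which is invariant under $\omega\mapsto-\omega$. We take it to be supported in, and non-zero on each of, four small balls in the interior of $B_\sigma$, centred on two perpendicular axes. The linearisation of $Z:=\mathrm{Ric}(h)+2h$ in the direction $\dot h$ is $\dot Z=-\frac12(\Delta+2)\dot h$. By unique continuation it is non-zero on each ball. If the balls are small, no non-zero rotation field preserves its support.

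Consider $h_0+\mu\dot h+\chi(h_m-h_0)$, where $\chi$ is radial, vanishes near the centre and the four balls, and equals $1$ near $\partial B_\sigma$ and outside. Its scalar curvature $R$ satisfies $R+6=O(\mu^2+|m|)$. Apply Theorem \ref{gluing} on $B_\sigma$. The static potentials of $h_0$ are spanned by $\Omega^{-1}$ and three odd functions. By parity, the corrected metric has $R=-6$ as soon as
\[
\int_{B_\sigma}(R+6)\,\Omega^{-1}\,\vol_{h_0}=16\pi m+O(\mu^2+m^2)
\]
vanishes. Here we integrated the linear term by parts. The intermediate value theorem gives a zero with $m=O(\mu^2)$. The resulting metric is $h=h_0+\mu\dot h+O(\mu^2)$. It is not hyperbolic for small $\mu\ne0$. So $m>0$ by the positive mass theorem \cite{Wang,CH}.

A KID of $(h,0)$ consists of a Killing field $Y$ and a function $N$ with $\nabla^2N=N(Z+h)$. On $B_{2\sigma}\setminus B_\sigma$, the field $Y$ is a rotation and $N$ is a multiple of $(1+r^2-2m/r)^{1/2}$. Suppose that this multiple is positive. Since $\Delta N=3N$, we have $N\ge0$ on $B_{2\sigma}$. Since $Z$ is trace free and divergence free,
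\[
0\le\int_{B_{2\sigma}}N|Z|^2=\int_{\partial B_{2\sigma}}Z(\nabla N,e)=-\int_{\partial B_{2\sigma}}\frac{2m}{r^3}\Big(r+\frac m{r^2}\Big)<0\;,
\]
where $e$ is the outer unit normal. Hence $N=0$. If there were a non-zero $Y$ for a sequence $\mu\to0$, then after normalisation these fields would subconverge to a non-zero rotation field. From $\mathcal L_Y(Z/\mu)=0$, the limit would preserve $\dot Z$. This is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{conclusion}

Suppose that the theorem fails for some $k$, $\delta$ and $K$. Then:
\begin{equation}\label{hyp}
\begin{split}
&\textnormal{Every smooth solution $g$ near $\so$ with $\|g\|_{k,0}<\delta$ which is Schwarzschild--AdS}\\[-2pt]
&\textnormal{near $\I$ has a smooth development $g'\in\U$ with $\sup\nolimits_\tau E_k(g',\tau)\le K$.}
\end{split}
\end{equation}
We fix a large number $\beta$, depending only on $k$, $\delta$ and $K$.

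\medskip
\emph{Step 1: The boosts.} For $s\in[0,2\pi]$, map $\I$ into the null cone of $\R^{2,3}$ by
\[
(t,\omega)\mapsto\big(\cos(t-s),\sin(t-s),\omega\big)\;.
\]
Let $A_s^{-1}$ be the isometry of AdS given by the boost of rapidity $\beta$ in the plane of the first axis and $\omega_0$, followed by a time translation. We choose the translation so that the slice $A_s(\so)$ contains the point $\{t=\theta=0\}$. On $\I$ we have $(A_s^{-1})^*b=\varpi^{-2}b$, where
\[
\varpi^2=\big(\cosh\beta\,\cos(t-s)-\sinh\beta\;\omega\cdot\omega_0\big)^2+\sin^2(t-s)\;.
\]
At $(s,\omega_0)$ the differential of $A_s$ is the dilation by $e^{-\beta}$. Hence for covectors on $\I$
\begin{equation}\label{boost}
(A_s^*\xi)(\partial_t)=e^{-\beta}\,\xi(\partial_t)\ \textnormal{ if $\xi$ is based at }(s,\omega_0)\;,\qquad|A_s^*\xi|_b\ge|\sin(t-s)|\,|\xi|_b\ \textnormal{ in general.}
\end{equation}
The slices $A_s(\so)$ form a compact family of spacelike hypersurfaces through $\{t=\theta=0\}$. So they lie in $\{|t|\le\frac\pi2-3\sigma\}$ for some $\sigma=\sigma(\beta)>0$.

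\medskip
\emph{Step 2: The lump in two frames.} Take data $(h,0)$ from Lemma \ref{lump} with this $\sigma$ and $l=k+10$. Solve \eqref{EE} on the slab $\{|t|<\frac\pi2-2\sigma\}$, in the wave map gauge relative to a static metric which is close to AdS and equals Schwarzschild--AdS for $\theta\ge\sigma$. In this slab the domain of influence of $B_\sigma$ stays away from $\I$. So only the usual Cauchy problem is involved. We obtain a smooth solution $g_{\mathrm{rest}}$ which equals Schwarzschild--AdS near $\I$ and is as close to $g_0$ in $C^{k+3}$ as we wish.

For each $s$, the metric $g_s:=\Omega^2A_s^*\gh_{\mathrm{rest}}$ is a solution near $\so$. Since $\beta$ is already fixed, we can take the lump so small that $g_{\mathrm{rest}}$ and all $g_s$ have $\|\cdot\|_{k,0}<\delta/2$ and are within $\eo/2$ of $g_0$ in $C^{20}$. The points of $B_{2\sigma}$ have distance at least $\frac\pi2-2\sigma$ from $\I$, so they lie in the domain of dependence of $A_s(\so)$. A KID of $g_s$ would thus induce one on $B_{2\sigma}$. Hence $g_s$ has no KIDs.

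\medskip
\emph{Step 3: The blue-shifted ray.} By \eqref{hyp}, $g_{\mathrm{rest}}$ has a development $g'_{\mathrm{rest}}\in\U$. Its mass is not zero. Let $s$, $j$ and $(q_i,\xi_i)$ be given by Theorem \ref{accumulate} for $g'_{\mathrm{rest}}$.

By \eqref{hyp}, $g_s$ also has a development $g_s'\in\U$. We apply Lemma \ref{unique} twice. It first gives an isometry from the whole slab of $g_{\mathrm{rest}}$ into $g'_{\mathrm{rest}}$. It then gives an isometry from $g'_s$ to $g'_{\mathrm{rest}}$ which equals $A_s$ on $\I$. So $g'_s$ contains a ray with reflection points $\tilde q_i=A_s^{-1}q_i$ and tangential momenta $\tilde\xi_i=A_s^*\xi_i$. By Theorem \ref{accumulate} and \eqref{boost},
\begin{equation}\label{blue}
\frac{|\tilde\xi_j|_b}{\tilde\xi_0(\partial_t)}\ge\frac{\sin\frac12}{2e^{-\beta}}>\frac{e^\beta}5\;.
\end{equation}

The point $\iota^{-3}q_0$ lies to the past of $A_s(\so)$, and $\iota q_0$ and $q_j$ lie to its future. Since $A_s$ commutes with $\iota$, we get $-\pi<t(\tilde q_0)<3\pi$ and $t(\tilde q_j)>0$. After a small perturbation of the ray which preserves the lower bound $e^\beta/5$, it crosses $\so$ at an interior point $x$. Rescale its momentum $\xi$ there as in Theorem \ref{beam}. For a metric in $\U$, Hamilton's equations show that $\xi(\partial_t)$ changes by at most an absolute factor during a time $3\pi$. Thus $\tilde\xi_0(\partial_t)\ge c$ after the rescaling. By \eqref{blue} and Lemma \ref{generating} i), there is a time $T>0$ at which the ray is in the interior and
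\begin{equation}\label{gain}
\hat E(T)\ge c\,e^\beta\;,
\end{equation}
with an absolute constant $c$.

Any two developments of $g_s$ in $\U$ are related by an isometry which is the identity on $\so$ and on $\I$, by Lemma \ref{unique}. So the ray with data $(x,\xi)$ has the same $(\tilde q_j,\tilde\xi_j)$ in all of them, and \eqref{gain} holds in each of them for some $T$.

\medskip
\emph{Step 4: The beam.} Apply Theorem \ref{beam} to $g_s$ and $(x,\xi)$ with $\alpha=\delta/(4C_k)$. For large $\lambda$ the solutions $g_\lambda$ satisfy $\|g_\lambda\|_{k,0}<\delta$ and are Schwarzschild--AdS near $\I$. By \eqref{hyp} they have smooth developments in $\U$ with $E_k\le K$ at all times. Now \eqref{lower} and \eqref{gain} give
\[
K\ge c_k\,\delta^2\,e^{(2k+3)\beta}\;.
\]
This is false if $\beta$ was chosen large enough. Theorem \ref{main} is proved.\qed

\appendix

\section{The derivative of a minimax value}\label{minimax}

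The following lemma is of a standard type, cf.\ \cite{Vit}. We prove it because our functions are only $C^1$.

Let $S_\sigma=Q+F_\sigma$ on $\R^d$, with $\sigma$ in an interval. Here $Q$ is a non-degenerate quadratic form with negative and positive spaces $V_-$ and $V_+$. The function $F$ is $C^1$ in all variables, including $\sigma$, and bounded together with its first derivatives. Let $\Gamma$ be the set of continuous maps $V_-\to\R^d$ which agree with the inclusion outside a compact set. The minimax value is
\[
u(\sigma):=\inf_{\Phi\in\Gamma}\;\max_{V_-}\,S_\sigma\circ\Phi\;.
\]
By degree theory the image of each $\Phi\in\Gamma$ meets $V_+$. So $u$ is finite, and $u=0$ if $F=0$. It is monotone in $F$ and Lipschitz in $\sigma$. Let $K_\sigma$ be the compact set of critical points of $S_\sigma$ with value $u(\sigma)$.

\begin{lemma}\label{derivative}
If $u$ is differentiable at an interior point $\sigma$, then $K_\sigma\neq\emptyset$ and
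\[
\min_{K_\sigma}\partial_\sigma S\le u'(\sigma)\le\max_{K_\sigma}\partial_\sigma S\;.
\]
\end{lemma}

\begin{proof}
Suppose that $\partial_\sigma S<L$ on $K_\sigma$. We show that $u'(\sigma)\le L$. Let $\mathcal N$ be a bounded open neighbourhood of $K_\sigma$ on whose closure $\partial_\sigma S<L$. Since $|dS_\sigma|\to\infty$ at infinity, there are $\epsilon>0$ and a locally Lipschitz vector field $X$ with the following properties:
\begin{enumerate}[i)]
\item $|X|\le1$ and $dS_\sigma(X)\le0$ everywhere,
\item $dS_\sigma(X)\le-\epsilon$ on $\{|S_\sigma-u(\sigma)|\le\epsilon\}\setminus\mathcal N$,
\item $X=0$ on $\{S_\sigma\le u(\sigma)-2\epsilon\}$.
\end{enumerate}
By iii), the flow of $X$ preserves $\Gamma$. For small $h>0$ take $\Phi\in\Gamma$ with $S_\sigma\circ\Phi\le u(\sigma)+h^2$, and let it flow for a time $Rh$, where $R$ is a large constant.

A trajectory which meets $\mathcal N$ ends within distance $Rh$ of $\mathcal N$. At its end point $S_{\sigma+h}\le u(\sigma)+h^2+Lh$. At the end point of any other trajectory,
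\[
S_{\sigma+h}\le u(\sigma)+\max(-\epsilon,\,h^2-\epsilon Rh)+Ch\;,
\]
which gives the same bound if $R$ is large. Hence $u'(\sigma)\le L$.

If $K_\sigma$ were empty, $L$ would be arbitrary, which is absurd. The lower bound follows by reversing the direction of $\sigma$.
\end{proof}

\end{document}
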